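\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,bm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmunnumbered}{Theorem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\res{res}
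\DeclareMathOperator\st{st}
\DeclareMathOperator\tv{tv}
\DeclareMathOperator\dist{dist}

\title{Leading coefficients and distal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shelah's conjecture on NIP fields, and the henselianity conjecture, for all fields interpretable in distal structures. This completes the classification of the fields that have a distal expansion. We also show that $(\R;+,\cdot,2^{\Z}3^{\Z})$ has no distal expansion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Distality, a notion due to Simon~\cite{Simon}, singles out the NIP structures that have no stable part. The fields $\R$ and $\Q_p$ are distal, and $\CC$ becomes distal once $\R$ is named. Chernikov and Starchenko~\cite{CS} proved a strong Erd\H{o}s--Hajnal property for distal structures, and deduced that no infinite field of positive characteristic is interpretable in one. Here we determine which fields are.

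\medskip\noindent
An answer was proposed by Aschenbrenner, Chernikov, Gehret and Ziegler~\cite[Corollary 6.15]{ACGZ}, who derived it from two conjectures. The first, that every ordered abelian group has a distal expansion, was recently proved by Okura~\cite{Okura}. The second is \emph{Shelah's conjecture}: an infinite NIP field is separably closed, real closed, or has a nontrivial henselian valuation. This is known for fields of finite dp-rank~\cite{J6} and for large stable fields~\cite{JTWY}; see~\cite{CFTY,JY} for recent work on the stable case. By~\cite{HHJ} it implies the \emph{henselianity conjecture}, that NIP valuation rings are henselian. Johnson conjectures more generally that every NIP integral domain is a henselian local ring, and has proved this in positive characteristic and in finite dp-rank~\cite{JFp,JNoeth}. These results do not cover the distal setting, where infinite fields have characteristic zero and need not be strongly dependent. We prove both conjectures in that setting.

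\begin{thmunnumbered}[\ref{main}]
An infinite field interpretable in a distal structure has a henselian valuation, possibly trivial, whose residue field is real closed, algebraically closed of characteristic zero, or finite.
\end{thmunnumbered}

\begin{thmunnumbered}[\ref{domains}]
An integral domain interpretable in a distal structure is a henselian local ring.
\end{thmunnumbered}

\medskip\noindent
Our argument has a parallel in the construction of Hamel spaces by Gehret and Nell~\cite{GN}. To find a distal expansion of $(\R;+,<,H)$, where $H$ is a dense Hamel basis, they write a vector as $q_1h_1+\cdots+q_nh_n$ with $h_1<\cdots<h_n$ in $H$, and add a valuation and a second ordering that read off its leading term $q_1h_1$. However large $n$ is, the position of a typical point of $\Z h_1+\cdots+\Z h_n$ in the new ordering is then decided by the single coefficient $q_1$.

\medskip\noindent
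In the opposite direction, we recover leading coefficients from distality. Let $K$ be a field in a distal structure, and fix a definable family of subsets of $K$. For each finitely generated subgroup $\Lambda$ of $K$ we construct a subgroup $P\subseteq\Lambda$ and a subspace $V\subseteq\Lambda\otimes\R$ of ``lower order terms''. The index of $P$ and the codimension of $V$ are bounded independently of $\Lambda$, and near a suitable point, lower order terms do not affect membership in a set from the family. When $\Lambda$ runs through the values of the forms of degree $0,1,2,\ldots$ at a tuple from $K$, the lower order terms make up two homogeneous ideals. These cut out finitely many points of projective space, over finite fields and over $\R$. A Hamel space has two independent leading coefficients, one for each ordering. In a field there is room for only one point, because a quadratic equation has at most two roots. That point gives a valuation, and its uniqueness makes the valuation henselian.

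\medskip\noindent
Several ingredients have precedents. Approximate stabilizers of sets of bounded VC-dimension are studied in~\cite{AFZ,CP,Sisask}, and Lemma~\ref{periods}(3) is Bogolyubov's classical argument. Proposition~\ref{domination} is a finitary relative of the compact domination obtained from smooth measures in~\cite{HPS}. Excluding two independent topologies by a map of degree two, and deducing henselianity from uniqueness on finite extensions, are ideas from Johnson's work on fields of finite dp-rank~\cite{J2,J6}.

\medskip\noindent
In \S\ref{prelim} we list the consequences of distality that we need. In \S\ref{leading} we construct $P$ and $V$, using only NIP. In \S\ref{domsection} we use distality to show that they control definable sets.

\medskip\noindent
In \S\ref{pointsection}, the heart of the paper, we attach a unique point to each tuple from $K$. In \S\ref{henselsection} we deduce the two theorems above and classify the fields with a distal expansion (Corollary~\ref{classification}).

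\medskip\noindent
In \S\ref{pairs} we turn to expansions of the real field by dense multiplicative groups. Simon asked whether these have distal expansions~\cite[Question 1]{Nell}. We show that in general they do not, and close with two questions.

\subsection*{Conventions}
Rings are commutative with $1$, and ``definable'' allows parameters. A structure \textbf{has a distal expansion} if some model of its theory expands to a distal structure. For valuation theory we refer to~\cite{EP}.

\medskip\noindent
A \textbf{measure} is always a finitely supported probability measure. We put $\tv(\mu,\nu):=\max_X|\mu(X)-\nu(X)|$. We write $\mu*\nu$ for convolution, and $c_*\mu$ for the image of $\mu$ under multiplication by $c$. A \textbf{seminorm} on an abelian group is a nonnegative, even, subadditive function that vanishes at $0$. A set \textbf{separates} two points if it contains exactly one of them. For an abelian group $\Lambda$ we put $\Lambda_{\Q}:=\Lambda\otimes\Q$ and $\Lambda_{\R}:=\Lambda\otimes\R$.

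\section{Preliminaries on distality}\label{prelim}

\noindent
\emph{From now on we work in a distal structure $\bm M$, and $K$ is an infinite definable field.}

\medskip\noindent
Distal structures are NIP. Distality is preserved by naming constants, by adding imaginary sorts, and by passing to the induced structure on a definable set~\cite[\S1]{ACGZ}. So we assume $\bm M=\bm M^{\mathrm{eq}}$, and then ``interpretable'' means ``definable''. The field $K$ has characteristic zero~\cite[Corollary 6.3]{CS}.

\begin{definition}
A \textbf{family} is a nonempty uniformly definable family of subsets of $K$. It is \textbf{affine} if it is closed under complements and under $X\mapsto\{x:cx+a\in X\}$ for all $a,c\in K$.
\end{definition}

\noindent
Any finitely many families are contained in a single affine family. By NIP, a family and its dual have finite VC-dimension. The packing theorem~\cite{Haussler} and the VC theorem (see~\cite[\S2.2]{CS}) therefore give the following.

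\begin{fact}\label{VC}
For each family $\cF$ there are $d,k\geq1$ such that for all $\epsilon\in(0,1]$, all measures $\mu$ on $K$, and all measures $\nu$ on $\cF$:
\begin{enumerate}
\item if $X_1,\ldots,X_l\in\cF$ and $\mu(X_i\triangle X_j)\geq\epsilon$ for $i\neq j$, then $l\leq(2/\epsilon)^d$;
\item if $a_1,\ldots,a_l\in K$ and $\nu\{X:X\text{ separates }a_i,a_j\}\geq\epsilon$ for $i\neq j$, then $l\leq(2/\epsilon)^d$;
\item there are $a_1,\ldots,a_k\in K$ with $\big|\mu(X)-\frac1k\#\{i:a_i\in X\}\big|\leq\frac1{10}$ for all $X\in\cF$.
\end{enumerate}
\end{fact}

\begin{fact}\label{EH}
For each family $\cF$ there are a family $\cG$ and $\delta>0$ with the following property. Given $Y\in\cF$ and measures $\mu,\nu$ on $K$, there are $C\in\cG$ and $D\subseteq K$ such that $\mu(C)\geq\delta$, $\nu(D)\geq\delta$, and $C+D$ is contained in $Y$ or disjoint from $Y$.
\end{fact}

\noindent
This is an instance of the definable strong Erd\H{o}s--Hajnal property~\cite[Theorem 3.1]{CS}. Write $\cF=\{Y_b\}_b$, and apply that theorem to the relation $x+y\in Y_b$ between $x$ and $(y,b)$, taking as second measure the product of $\nu$ with a point mass.

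\section{Leading coefficients}\label{leading}

\noindent
\emph{In this section $\cF$ is an affine family.} For a measure $\mu$ on $K$ and $a\in K$, put
\[
\Delta_\mu(a) \ := \ \max_{X\in\cF}\ \mu\big(X\triangle(X-a)\big).
\]

\begin{lemma}\label{basic}
Let $\mu,\nu$ be measures on $K$, and let $a,c\in K$.
\begin{enumerate}
\item $\Delta_\mu$ is a seminorm on $(K,+)$.
\item $\Delta_{c_*\mu}(ca)\leq\Delta_\mu(a)$ and $\Delta_{\mu*\nu}\leq\Delta_\mu$.
\item $\Delta_\mu\leq\Delta_\nu+\tv(\mu,\nu)$. If $\mu\leq C\nu$ for a real number $C$, then $\Delta_\mu\leq C\Delta_\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\cF$ is closed under translations. For the first inequality of (2), replace $X$ by $\{x:cx\in X\}$. For the second, $\mu*\nu$ is an average of translates of $\mu$, and translating $\mu$ does not change $\Delta_\mu$. Part (3) is immediate.
\end{proof}

\begin{definition}
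A \textbf{lattice} is a free abelian group $\Lambda$ of finite positive rank, together with a homomorphism $x\mapsto\bar x:\Lambda\to(K,+)$, not necessarily injective. A \textbf{morphism} of lattices is a homomorphism $\iota:\Lambda'\to\Lambda$ for which there is $c\in K$ with $\overline{\iota x}=c\bar x$ for all $x\in\Lambda'$.
\end{definition}

\noindent
Given a lattice $\Lambda$, we write $n$ for its rank and fix a basis, so that $\Lambda=\Z^n$ and $\Lambda_\R=\R^n$. Let $|\cdot|$ be the maximum norm, and $\mu_N$ the uniform measure on $B_N:=\{0,\ldots,N-1\}^n$. For a measure $\nu$ on $\Lambda$ with image $\bar\nu$ on $K$, we abbreviate $\Delta_{\bar\nu}(\bar h)$ to $\Delta_\nu(h)$, and we put $\Delta_N:=\Delta_{\mu_N}$.

\medskip\noindent
Translation by $x$ moves $\mu_N$ by at most $n|x|/N$ in total variation. Comparing $\mu_N$ with $\nu*\mu_N$, we get
\begin{equation}\label{folner}
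\Delta_N(h) \ \leq \ \Delta_\nu(h)+nR/N\qquad\text{if $\nu$ is supported on }\{x:|x|\leq R\}.
\end{equation}

\subsection{The finite part}
By \eqref{folner}, for $h\in\Lambda$ we have
\[
\|h\| \ := \ \inf_\nu\Delta_\nu(h) \ = \ \lim_{N\to\infty}\Delta_N(h),
\]
where $\nu$ ranges over the measures on $\Lambda$. Thus $\|\cdot\|$ is a seminorm that does not depend on the basis. By Lemma~\ref{basic}(2), $\|\iota h\|\leq\|h\|$ for every morphism $\iota$. In particular, $\|kh\|\leq\|h\|$ for all $k\in\Z$.

\begin{lemma}\label{bounded}
For each $\epsilon>0$ there is $k(\epsilon)\geq 1$ such that every lattice is covered by $k(\epsilon)$ open $\|\cdot\|$-balls of radius $\epsilon$.
\end{lemma}
\begin{proof}
We may assume $\epsilon\leq1$. Let $h_1,\ldots,h_k\in\Lambda$ have pairwise distances at least $\epsilon$. It suffices to bound $k$. Take $N$ with $n|h_i|/N\leq\epsilon/8$ for all $i$, and give $\cF$ the pseudometric $\bar\mu_N(X\triangle X')$. By Fact~\ref{VC}(1) there are $X_1,\ldots,X_l\in\cF$, with $l\leq(16/\epsilon)^d$, such that each $X\in\cF$ is within $\epsilon/8$ of some $X_s$.

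For each $i$ choose $f_i:\{1,\ldots,l\}\to\{1,\ldots,l\}$ such that $X_s-\bar h_i$ is within $\epsilon/8$ of $X_{f_i(s)}$ for all $s$. If $X$ is within $\epsilon/8$ of $X_s$, then $X-\bar h_i$ is within $\epsilon/4$ of $X_s-\bar h_i$, and so within $3\epsilon/8$ of $X_{f_i(s)}$. Hence $f_i=f_j$ implies $\Delta_N(h_j-h_i)\leq3\epsilon/4$, and so $i=j$. Thus $k\leq l^l$.
\end{proof}

\begin{definition}
A \textbf{test} is a pair $\sigma=(\cF,L)$ consisting of an affine family and a real number $L\geq1$. A character $\chi:\Lambda\to\{z\in\CC:|z|=1\}$ is \textbf{$L$-Lipschitz} if $|\chi(h)-1|\leq L\|h\|$ for all $h\in\Lambda$. Let $P_\sigma(\Lambda)$ be the intersection of the kernels of the $L$-Lipschitz characters of $\Lambda$.
\end{definition}

\begin{lemma}\label{periods}
Let $\sigma=(\cF,L)$.
\begin{enumerate}
\item Every morphism $\iota:\Lambda'\to\Lambda$ maps $P_\sigma(\Lambda')$ into $P_\sigma(\Lambda)$.
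\item There is $s=s(\sigma)$ such that for every lattice $\Lambda$, the index of $P_\sigma(\Lambda)$ is at most $s^s$, and $\|h\|\geq1/(sL)$ for all $h\in\Lambda\setminus P_\sigma(\Lambda)$.
\item For each $\epsilon>0$ there is $L'$ such that $\|h\|<\epsilon$ for all lattices $\Lambda$ and all $h\in P_{(\cF,L')}(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\chi$ is $L$-Lipschitz, then so is $\chi\circ\iota$.

(2) Cover $\Lambda$ by $k:=k(1/(4L))$ balls of radius $1/(4L)$, and partition the circle into $26$ arcs of length less than $1/4$. Suppose two $L$-Lipschitz characters take values in the same arc at each of the $k$ centers. Then they differ everywhere by less than $1$, so their quotient is trivial. Hence there are at most $s:=26^k$ such characters. Powers of $L$-Lipschitz characters are $L$-Lipschitz, since multiplication by an integer is a morphism. So each has order at most $s$, and both assertions follow.

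(3) We may assume $\epsilon\leq1$. By Lemma~\ref{bounded}, the Hausdorff completion $G$ of $(\Lambda,\|\cdot\|)$ is a compact group. Give it the Haar probability measure, and let $g(x):=\max(0,1-4\|x\|/\epsilon)$. The Fourier coefficients $\hat g(\chi)$ are real, $\sum_\chi\hat g(\chi)^2\leq1$, and $\int g\geq\beta:=1/(2k(\epsilon/8))$. Comparing $g$ with its translate by $h$ gives
\[
|\chi(h)-1|\cdot|\hat g(\chi)| \ \leq \ 4\|h\|/\epsilon.
\]
So each $\chi$ with $|\hat g(\chi)|\geq\beta^2/2$ is $L'$-Lipschitz on $\Lambda$, where $L':=8/(\epsilon\beta^2)$. For $h\in P_{(\cF,L')}(\Lambda)$ we get
\[
(g*g*g*g)(h) \ = \ \sum_\chi\hat g(\chi)^4\chi(h) \ \geq \ \beta^4-\beta^4/4 \ > \ 0.
\]
Thus the image of $h$ in $G$ is a sum of four elements of norm less than $\epsilon/4$.
\end{proof}

\subsection{The real part}
We next consider translations whose size is comparable to that of the box $B_N$.

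\begin{lemma}\label{continuity}
For each $\epsilon>0$ there are integers $q,R\geq1$ such that $\Delta_N(h)\leq\epsilon+nR|h|/N$ for all lattices $\Lambda$, all $h\in q\Lambda$, and all $N\geq1$.
\end{lemma}
\begin{proof}
Lemma~\ref{bounded}, applied to the lattice $\Z\subseteq K$, gives $q\geq1$ with $\|q\|<\epsilon$. Take $R$ with $\Delta_R(q)<\epsilon$ in that lattice. Given $h=qh'\in q\Lambda$, let $\nu$ be the distribution of $ih'$ for $i$ uniform in $\{0,\ldots,R-1\}$. Then $\Delta_\nu(h)<\epsilon$ by Lemma~\ref{basic}(2). Now apply \eqref{folner}.
\end{proof}

\noindent
Since $\mu_{kN}=(k_*\mu_N)*\mu_k=\mu_N*(N_*\mu_k)$, Lemma~\ref{basic}(2) gives
\begin{equation}\label{scaling}
\Delta_{kN}(kh)\leq\Delta_N(h)\quad\text{and}\quad\Delta_{kN}(h)\leq\Delta_N(h)\qquad(k\geq1).
\end{equation}
For $w\in\Lambda_\Q$ put
\[
\rho(w) \ := \ \inf\{\Delta_N(Nw):N\geq1,\ Nw\in\Lambda\}.
\]
By the first inequality in \eqref{scaling}, $\rho(w)$ is the limit of $\Delta_N(Nw)$ along the divisibility ordering. So $\rho$ is a seminorm. By the second, $\rho(w/k)\leq\rho(w)$. Lemma~\ref{continuity} gives $\rho(w)\leq\epsilon+nR|w|$, so $\rho$ is uniformly continuous and extends to a continuous seminorm on $\Lambda_\R$. For $\sigma=(\cF,L)$ put
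\[
V_\sigma(\Lambda) \ := \ \{w\in\Lambda_\R:\rho(w)=0\}.
\]
This is a closed divisible subgroup of $\Lambda_\R$, hence a linear subspace.

\begin{lemma}\label{subspace}
Let $\sigma=(\cF,L)$, and let $d$ be as in Fact~\ref{VC}.
\begin{enumerate}
\item Every morphism $\iota:\Lambda'\to\Lambda$ maps $V_\sigma(\Lambda')$ into $V_\sigma(\Lambda)$. In particular, $V_\sigma(\Lambda)$ does not depend on the basis.
\item $V_\sigma(\Lambda)$ has codimension at most $d$ in $\Lambda_\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take an integer $R\geq1$ with $|\iota x|\leq R|x|$ for all $x$. Let $\mu$ be the image under $\iota$ of the measure $\mu_N$ of $\Lambda'$, and let $\nu$ be uniform on $\Lambda\cap[-RN,(R+1)N)^n$. On $\Lambda$ we have $\mu_N\leq(2R+1)^n(\mu*\nu)$. By Lemma~\ref{basic}, $\Delta_N(\iota h)\leq(2R+1)^n\Delta_N(h)$. Hence $\rho(\iota w)\leq(2R+1)^n\rho(w)$.

(2) Let $U$ be a complement of $V_\sigma(\Lambda)$ spanned by basis vectors, and assume $U\neq0$. Take $c>0$ with $\rho\geq3c$ on the compact set $\Sigma:=\{w\in U:\frac12\leq|w|\leq1\}$. Choose rational points $w_1,\ldots,w_p\in\Sigma$ such that each $w\in\Sigma$ satisfies $\rho(w-w_i)<c$ for some $i$.

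Fix $k\geq2$. Take a multiple $N$ of $k$ so divisible that all $Nw_i$ lie in $\Lambda$, and each $w$ in the finite set $\Sigma\cap\frac1k\Lambda$ satisfies $\Delta_N(Nw-Nw_i)<c$ for some $i$. Choose $X_i\in\cF$ attaining the maximum $\Delta_N(Nw_i)\geq3c$, and identify $X_i$ with its preimage in $\Lambda$.

Let $u,u'$ be distinct points of $E:=U\cap\frac1kB_k$. There is an integer $l$ with $1\leq l\leq k$ and $w:=l(u'-u)\in\Sigma$. For some $i$, the set $X_i$ separates $x$ and $x+Nw$ for at least $2cN^n$ points $x\in B_N$. For each such $x$ there is $j\in\{0,\ldots,l-1\}$ such that $X_i$ separates $x+jN(u'-u)$ and $x+(j+1)N(u'-u)$. Then $X_i-a$ separates $Nu$ and $Nu'$, where
\[
a \ := \ x+jN(u'-u)-Nu \ \in \ \Lambda\cap[-2N,2N)^n.
\]
Each $a$ arises from at most $k$ points $x$. So if $i\in\{1,\ldots,p\}$ and $a\in\Lambda\cap[-2N,2N)^n$ are chosen uniformly, then $X_i-a$ separates any two given points of $NE$ with probability at least $2c/(4^npk)$. Fact~\ref{VC}(2) gives
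\[
k^{\dim U} \ = \ \#E \ \leq \ (4^npk/c)^d.
\]
As $k$ was arbitrary, $\dim U\leq d$.
\end{proof}

\noindent
If $\bar h=0$, then $h$ lies in both $P_\sigma(\Lambda)$ and $V_\sigma(\Lambda)$. We write $(\cF,L)\leq(\cG,L')$ if $\cF\subseteq\cG$ and $L\leq L'$. This ordering of tests is directed, and $P_\sigma(\Lambda)$ and $V_\sigma(\Lambda)$ decrease as $\sigma$ increases.

\begin{example}
These definitions also make sense for the half-lines of the second ordering of the Hamel space in~\cite{GN}. On $\Lambda=\Z h_1+\cdots+\Z h_n$, with $h_1<\cdots<h_n$ in $H$, that ordering is lexicographic. Here $\|\cdot\|=0$ and $\rho(w)=\min(1,|w_1|)$. So the quotient map $\Lambda_\R\to\Lambda_\R/V_\sigma(\Lambda)$ is the coefficient of $h_1$.
\end{example}

\subsection{Separation}
The next lemma gives definable sets whose complexity does not depend on the lattice.

\begin{lemma}\label{separation}
There is an affine family $\cF'$ with the following property. If $\mu$ is a measure on $K$ and $\Delta_\mu(a)>0$, then there is $X\in\cF'$ such that
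\[
y\in X\quad\text{and}\quad a+y\notin X\qquad\text{whenever }\Delta_\mu(y)\leq\Delta_\mu(a)/10.
\]
\end{lemma}
\begin{proof}
Since $\cF$ is closed under complements, there is $X_0\in\cF$ such that $X_0\setminus(X_0-a)$ has $\mu$-measure at least $\Delta_\mu(a)/2$. Let $\mu'$ be $\mu$ conditioned on this set. For $y$ as in the statement,
\[
\mu'(X_0-y)\geq\tfrac45\quad\text{and}\quad\mu'(X_0-a-y)\leq\tfrac15.
\]
Take $a_1,\ldots,a_k$ for $\mu'$ as in Fact~\ref{VC}(3). Let $X$ be the set of $x$ such that $a_i+x\in X_0$ for more than half of the indices $i$. Then $X$ is as required. As $k$ depends only on $\cF$, all such sets lie in one affine family.
\end{proof}

\section{Domination by leading coefficients}\label{domsection}

\noindent
\emph{For the rest of the paper $Q_j:=j!$ and $N_j:=Q_j^2$. The word ``eventually'' and the symbols $O$ and $o$ refer to $j\to\infty$, with everything else fixed.}

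\begin{definition}
A sequence $(h_j)$ in a lattice $\Lambda$ is \textbf{$\sigma$-negligible} if
\[
h_j\in P_\sigma(\Lambda)\text{ for all }j,\qquad|h_j|=O(N_j),\qquad\dist\big(h_j,V_\sigma(\Lambda)\big)=o(N_j).
\]
A test $\sigma$ \textbf{dominates} a family $\cF$ if the following holds for every lattice $\Lambda$, every $\theta>0$, and every sequence $(Y_j)$ in $\cF$. There is a sequence $(g_j)$ in $\Lambda$ with $|g_j|\leq\theta N_j$ such that, for every $\sigma$-negligible sequence $(h_j)$, eventually
\[
\bar g_j\in Y_j \ \Longleftrightarrow \ \bar g_j+\bar h_j\in Y_j.
\]
\end{definition}

\begin{prop}\label{domination}
Every family is dominated by all sufficiently large tests.
\end{prop}
\begin{proof}
Larger tests have fewer negligible sequences, so it suffices to find one test. Given the family, take $\cG$ and $\delta$ as in Fact~\ref{EH}, with $\cG$ affine. All seminorms in this proof are those of $\cG$. Put $\epsilon:=\delta^2/12$. By Lemma~\ref{periods}(3) there is $\sigma=(\cG,L)$ such that $\|\cdot\|<\epsilon$ on $P_\sigma(\Lambda)$ for all $\Lambda$.

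Let $\Lambda$, $\theta$ and $(Y_j)$ be given. Take an integer $\kappa\geq(n+1)/\theta$ and put $M_j:=N_j/\kappa$. We may ignore the finitely many $j$ for which $M_j\notin\Z$. Apply Fact~\ref{EH} to $Y_j$ and the measures $\bar\mu_{M_j}$ and $\bar\mu_{nM_j}$, to get $C_j$ and $D_j$. At least $\delta^2M_j^n(nM_j)^n$ pairs $(x,x')\in B_{M_j}\times B_{nM_j}$ satisfy $\bar x\in C_j$ and $\bar x'\in D_j$. Their sums lie in $B_{(n+1)M_j}$, and $(1+1/n)^n<3$. So there is $g_j\in B_{(n+1)M_j}$ with
\[
\mu_{M_j}\{x:\bar x\in C_j,\ \bar g_j-\bar x\in D_j\} \ > \ \delta^2/3 \ = \ 4\epsilon.
\]
If $\Delta_{M_j}(h)\leq4\epsilon$, then one of these $x$ also satisfies $\bar x+\bar h\in C_j$. In that case $\bar g_j$ and $\bar g_j+\bar h$ both lie in $C_j+D_j$, so $Y_j$ does not separate them.

It remains to show that a $\sigma$-negligible sequence $(h_j)$ eventually satisfies $\Delta_{M_j}(h_j)\leq4\epsilon$. Suppose this fails along a subsequence. Take $q,R$ for $\epsilon$ as in Lemma~\ref{continuity}. Passing to a further subsequence, we arrange that $h_j/M_j$ converges to some $w\in V_\sigma(\Lambda)$, and that all $h_j$ are congruent modulo $q\Lambda$ to a single $h\in P_\sigma(\Lambda)$. Choose $w'\in\Lambda_\Q$ with $\rho(w')<\epsilon$ and $nR|w-w'|<\epsilon$. Eventually
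\[
h_j \ = \ h+M_jw'+h_j'\qquad\text{with }M_jw',\,h_j'\in q\Lambda,
\]
and $h_j'/M_j\to w-w'$. Along the subsequence we therefore have
\[
\limsup\Delta_{M_j}(h_j) \ \leq \ \|h\|+\rho(w')+\epsilon+nR|w-w'| \ < \ 4\epsilon,
\]
a contradiction.
\end{proof}

\begin{cor}\label{subgroups}
Let $Y$ be a definable subgroup of $(K,+)$, and let $\sigma$ dominate $\{Y\}$. Let $H$ be a subgroup of a lattice $\Lambda$ such that
\[
H+P_\sigma(\Lambda)=\Lambda\quad\text{and}\quad H_\R+V_\sigma(\Lambda)=\Lambda_\R.
\]
If $\bar x\in Y$ for all $x\in H$, then $\bar b\in Y$ for all $b\in\Lambda$.
\end{cor}
\begin{proof}
Take $(g_j)$ for $\theta=1$ and $Y_j=Y$. Let $b\in\Lambda$. Choose $\xi_j\in H_\R$ with $|\xi_j|=O(N_j)$ and $b+\xi_j-g_j\in V_\sigma(\Lambda)$. The elements $x\in H$ with $b+x-g_j\in P_\sigma(\Lambda)$ form a coset of $H\cap P_\sigma(\Lambda)$, which has finite index in $H$. So there is such an element $x_j=\xi_j+O(1)$. Then $(b+x_j-g_j)$ is $\sigma$-negligible, and eventually
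\[
\bar g_j\in Y \ \Longleftrightarrow \ \bar b+\bar x_j\in Y \ \Longleftrightarrow \ \bar b\in Y.
\]
The case $b=0$ shows that eventually $\bar g_j\in Y$. The result follows.
\end{proof}

\section{The point of a tuple}\label{pointsection}

\noindent
\emph{In this section $r\geq0$, $S:=\Z[T_0,\ldots,T_r]$, and $t=(t_0,\ldots,t_r)$ is a nonzero element of $K^{r+1}$.}

\medskip\noindent
The group $S_m$ of forms of degree $m$ is a lattice, with $\bar f:=f(t)$. Multiplication by a form is a morphism of lattices. So by Lemmas~\ref{periods}(1) and~\ref{subspace}(1),
\[
P_\sigma(t):=\bigoplus_mP_\sigma(S_m)\subseteq S\qquad\text{and}\qquad V_\sigma(t):=\bigoplus_mV_\sigma(S_m)\subseteq S_\R
\]
are homogeneous ideals. The first contains a positive integer, since $S_0=\Z$. By Lemmas~\ref{periods}(2) and~\ref{subspace}(2), the following standard fact applies to both.

\begin{fact}\label{proj}
Let $F$ be $\R$ or a finite quotient of $\Z$. Let $I$ be a homogeneous ideal of $F[T]=F[T_0,\ldots,T_r]$ such that the $F$-modules $F[T]_m/I_m$ have bounded length. Then $\Proj(F[T]/I)=\Spec A$ for a finite $F$-algebra $A$, possibly zero, and there is an $F$-algebra homomorphism $\pi:F[T]\to A$ such that:
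\begin{enumerate}
\item for all large $m$, $\pi$ maps $F[T]_m$ onto $A$ with kernel $I_m$;
\item a form $f$ vanishes at a point of $\Spec A$ iff $\pi(f)$ lies in the corresponding maximal ideal.
\end{enumerate}
\end{fact}

\noindent
Indeed, the scheme has dimension at most zero, so it is the spectrum of an artinian ring and its twisting sheaf is trivial. A trivialization gives $\pi$, and (1) is Serre's theorem comparing a graded module with its sections in large degrees~\cite[\S2.3]{EGA}.

\medskip\noindent
Let $Z_\sigma(t)$ be the finite set
\[
\Proj\big(S/P_\sigma(t)\big) \ \sqcup \ \Proj\big(S_\R/V_\sigma(t)\big).
\]
Its elements are closed points of $\PP^r_{\FF_p}$, for various primes $p$, or of $\PP^r_\R$. It increases with $\sigma$.

\begin{thm}\label{point}
The set $\bigcup_\sigma Z_\sigma(t)$ has exactly one element $z(t)$. Moreover, there is a test $\sigma_0$ such that $z(t)\in Z_{\sigma_0}(t)$ for all $r$ and $t$.
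\end{thm}

\subsection{Proof of Theorem~\ref{point}}
Let $\sigma_0$ dominate the family whose only member is $\{0\}$. Suppose $Z_{\sigma_0}(t)=\emptyset$. Then for large $m$, Corollary~\ref{subgroups} applies to $\Lambda=S_m$ and $H=0$. It gives $t_i^m=0$ for all $i$, which is false. So it remains to prove uniqueness.

\medskip\noindent
\emph{In the rest of this subsection we assume, towards a contradiction, that $\sigma=(\cF,L)$ and that $z_1,z_2\in Z_\sigma(t)$ are distinct.} The symbols $\Delta$, $\|\cdot\|$ and $\rho$ refer to $\cF$.

\medskip\noindent
Put $\gamma:=1/(s(\sigma)L)$, and let $\cF'$ be as in Lemma~\ref{separation}. By Proposition~\ref{domination} and Lemma~\ref{periods}(3), there is a test $\tau\geq\sigma$ such that:
\begin{itemize}
\item[(a)] $\tau$ dominates the family of all sets $\{w(u-w):w\in X\cap X'\}$, where $u\in K$ and $X,X'\in\cF'$;
\item[(b)] $\|\cdot\|<\gamma/10$ on $P_\tau(\Lambda)$, for every lattice $\Lambda$.
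\end{itemize}
Put $J:=P_\tau(t)$, and let $q$ be a positive integer in $J$. Let $\pi:S\to A$ and $\pi':S_\R\to A'$ be given by Fact~\ref{proj} for $J$ and $V_\tau(t)$. Choose $m_0\geq1$ such that $J$ is generated in degrees at most $m_0$, and Fact~\ref{proj}(1) holds for $\pi$ and $\pi'$ in all degrees at least $m_0$. Put $m:=2m_0$.

\medskip\noindent
We will apply (a) to the lattice $\Lambda:=J_{2m}$, which has finite index in $S_{2m}$. For $f\in J_i$ with $i\leq 2m$, multiplication by $f$ is a morphism $S_{2m-i}\to\Lambda$, so $fJ_{2m-i}\subseteq P_\tau(\Lambda)$. Multiplication by $q$ is a morphism $S_{2m}\to\Lambda$. Therefore
\begin{equation}\label{square}
(J^2)_{2m}\subseteq P_\tau(\Lambda)\qquad\text{and}\qquad\Lambda_\R\cap\ker\pi'=V_\tau(S_{2m})\subseteq V_\tau(\Lambda).
\end{equation}

\medskip\noindent
Say that a sequence $(x_j)$ in $S_m$ \textbf{represents} $(e,e')\in A\times A'$ if $\pi(x_j)=e$ for all $j$, and $x_j=Q_j\xi+O(1)$ for some $\xi\in(S_m)_\R$ with $\pi'(\xi)=e'$. Every element of $A\times A'$ is represented, because $J_m$ has finite index in $S_m$. The artinian ring $A\times A'$ has spectrum $Z_\tau(t)$, so it has an idempotent that equals $1$ at $z_1$ and $0$ at $z_2$. Let $(a_j)$ represent this idempotent, and let $(b_j)$ represent the complementary one.

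\begin{lemma}[Separating the roots]\label{roots}
There is $\eta>0$ such that eventually there are $X_j,X_j'\in\cF'$ with
\[
\bar y\in X_j\cap X_j',\qquad\bar a_j+\bar y\notin X_j,\qquad\bar b_j+\bar y\notin X_j'
\]
for all $y\in J_m$ with $|y|\leq\eta Q_j$.
\end{lemma}
\begin{proof}
We construct $X_j$ using $z_1$. The set $X_j'$ is constructed in the same way using $z_2$, and we then take the smaller of the two values of $\eta$. For each $j$ there are only finitely many $y$ to consider.

\textbf{Case 1:} \emph{$z_1$ lies over a finite field.} Take $\eta:=1$. The form $a_j$ does not vanish at $z_1\in Z_\sigma(t)$, so $a_j\notin P_\sigma(S_m)$. By Lemma~\ref{periods}(2), $\Delta_N(a_j)\geq\|a_j\|\geq\gamma$ for all $N$. By (b), we can choose $N$, depending on $j$, such that $\Delta_N(y)<\gamma/10$ for all the relevant $y$. Now Lemma~\ref{separation} gives $X_j$.

\textbf{Case 2:} \emph{$z_1$ lies over $\R$.} Write $a_j=Q_j\alpha+O(1)$. The real form $\alpha$ does not vanish at $z_1\in Z_\sigma(t)$, so $\rho(\alpha)>0$. Take $\eta$ such that $\rho(w)<\rho(\alpha)/20$ whenever $|w|\leq\eta$. Eventually $\rho(a_j/Q_j)>\rho(\alpha)/2$. For such $j$, take $N=kQ_j$ so divisible that $\Delta_N(ky)<\rho(\alpha)/20$ for all the relevant $y$. We also have $\Delta_N(ka_j)>\rho(\alpha)/2$. Lemma~\ref{separation} gives $X\in\cF'$ with $k\bar y\in X$ and $k(\bar a_j+\bar y)\notin X$ for these $y$. Put $X_j:=\{x:kx\in X\}$.
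\end{proof}

\noindent
Fix $\eta$ as in Lemma~\ref{roots}.

\begin{lemma}[Solving up to lower order terms]\label{solve}
Suppose $(c_j)$ and $(d_j)$ represent complementary idempotents of $A\times A'$. Then there is $\theta>0$ with the following property. For every sequence $(g_j)$ in $\Lambda$ with $|g_j|\leq\theta N_j$, there are $y_j\in J_m$ such that eventually $|y_j|\leq\eta Q_j$, and
\[
h_j \ := \ (c_j+y_j)(d_j-y_j)-g_j
\]
is a $\tau$-negligible sequence in $\Lambda$.
\end{lemma}
\begin{proof}
Put $u_j:=d_j-c_j$. This sequence represents an element $(v,v')$ whose square is $1$, and
\[
(c_j+y)(d_j-y) \ = \ c_jd_j+u_jy-y^2.
\]

We first claim that $J_{2m}=u_jJ_m+(J^2)_{2m}$. The group $J_{2m}$ is generated by products $fp$ with $f\in J_i$, $i\leq m_0$, and $p\in S_{2m-i}$. Since $m-i\geq m_0$, there is $p'\in S_{m-i}$ with $\pi(p')=v\pi(p)$. Then $p-u_jp'\in J$, so $fp\in u_jfp'+J^2$. This proves the claim.

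We have $c_jd_j\in J_{2m}$. By the claim, the set
\[
E_j \ := \ \{y\in J_m:c_jd_j+u_jy-g_j\in J^2\}
\]
is nonempty. It is a union of cosets of $qJ_m$. So every point of $(S_m)_\R$ is within distance $O(1)$ of $E_j$, uniformly in $j$.

Next consider the map
\[
\Phi:(S_m)_\R\to A',\qquad\Phi(\xi):=v'\pi'(\xi)-\pi'(\xi)^2.
\]
It sends $0$ to $0$, and its derivative at $0$ is surjective. So there is $\theta>0$ such that $\Phi\big(\{\xi:|\xi|\leq\eta/2\}\big)$ contains $\pi'(g)$ for all $g\in\Lambda_\R$ with $|g|\leq\theta$.

Given $(g_j)$, choose $\xi_j$ with $|\xi_j|\leq\eta/2$ and $\Phi(\xi_j)=\pi'(g_j/N_j)$. Then choose $y_j\in E_j$ with $y_j=Q_j\xi_j+O(1)$. Eventually $|y_j|\leq\eta Q_j$. We have $h_j\in(J^2)_{2m}$ and $|h_j|=O(N_j)$. Since $\pi'(c_jd_j)=O(Q_j)$, we also have
\[
\pi'(h_j) \ = \ N_j\Phi(\xi_j)-\pi'(g_j)+O(Q_j) \ = \ O(Q_j).
\]
By \eqref{square}, $(h_j)$ is $\tau$-negligible.
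\end{proof}

\noindent
We now finish the proof. Take $\theta$ as in Lemma~\ref{solve} for both of the pairs $(c_j,d_j)=(0,a_j+b_j)$ and $(c_j,d_j)=(a_j,b_j)$. For large $j$ put
\[
Y_j \ := \ \{w(\bar a_j+\bar b_j-w):w\in X_j\cap X_j'\}.
\]
Let $(g_j)$ be given by (a) for $\Lambda$, $\theta$ and $(Y_j)$. Lemma~\ref{solve} gives $x_j,y_j\in J_m$, eventually of norm at most $\eta Q_j$, such that both
\[
x_j(a_j+b_j-x_j)-g_j\qquad\text{and}\qquad(a_j+y_j)(b_j-y_j)-g_j
\]
are $\tau$-negligible.

Let $j$ be large. Since $\bar x_j\in X_j\cap X_j'$, we have $\bar x_j(\bar a_j+\bar b_j-\bar x_j)\in Y_j$. Hence $\bar g_j\in Y_j$, and so $(\bar a_j+\bar y_j)(\bar b_j-\bar y_j)\in Y_j$. This means that some $w\in X_j\cap X_j'$ satisfies
\[
\big(w-(\bar a_j+\bar y_j)\big)\big(w-(\bar b_j-\bar y_j)\big) \ = \ 0.
\]
But $K$ is a field, and by Lemma~\ref{roots} neither $\bar a_j+\bar y_j$ nor $\bar b_j-\bar y_j$ lies in $X_j\cap X_j'$. This contradiction proves Theorem~\ref{point}.\qed

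\subsection{Functoriality}
Let $\Omega$ be $\overline{\FF}_p$ or $\CC$, according as $z(t)$ lies over $\FF_p$ or over $\R$. We now regard $z(t)$ as a finite set of conjugate points of $\PP^r(\Omega)$. By Theorem~\ref{point}, every projective zero of an ideal $P_\sigma(t)$ over a field $\overline{\FF}_\ell$, and of an ideal $V_\sigma(t)$ over $\CC$, belongs to $z(t)$.

\begin{lemma}\label{functorial}
Let $\zeta=(\zeta_0:\cdots:\zeta_r)\in z(t)$.
\begin{enumerate}
\item Every form in $S$ that vanishes at $t$ vanishes at $\zeta$.
\item $z(ct)=z(t)$ for $c\in K^\times$.
\item If $i_0,\ldots,i_l$ are distinct and $\zeta_{i_0},\ldots,\zeta_{i_l}$ are not all zero, then $(t_{i_0},\ldots,t_{i_l})\neq0$ and $(\zeta_{i_0}:\cdots:\zeta_{i_l})\in z(t_{i_0},\ldots,t_{i_l})$.
\item If $\phi:K\to K'$ is a definable field embedding, then $z(\phi t)=z(t)$, where $z(\phi t)$ is computed in $K'$.
\end{enumerate}
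Moreover, $\Omega$ does not depend on $r$ or $t$.
\end{lemma}
\begin{proof}
A form that vanishes at $t$ lies in $P_\sigma(t)$ and in $V_\sigma(t)$, which gives (1). The identity of $S_m$ is a morphism in both directions between the lattices given by $t$ and $ct$, which gives (2).

In (3), the subtuple is nonzero by (1). The inclusion of $\Z[T_{i_0},\ldots,T_{i_l}]$ in $S$ is a morphism in each degree. So the ideals of the subtuple are contained in those of $t$, and (3) follows.

For (4), let $\sigma_0=(\cF,L)$, and let $\cG$ be an affine family on $K'$ containing $\phi(X)$ for all $X\in\cF$. The seminorms on $S_m$ given by $\cG$ and $\phi t$ are at least those given by $\cF$ and $t$. Hence $Z_{\sigma_0}(t)\subseteq Z_{(\cG,L)}(\phi t)$, and uniqueness in $K'$ gives (4).

Finally, take $i$ with $\zeta_i\neq0$. By (3) and (2), $z(t)$ lies over the same field as $z(t_i)=z(1)$.
\end{proof}

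\section{Henselianity for distal fields}\label{henselsection}

\noindent
We can now prove the theorems stated in the introduction.

\begin{thm}\label{main}
$K$ has a henselian valuation ring $\cO_K$, possibly equal to $K$, whose residue field is real closed, algebraically closed of characteristic zero, or finite. In particular, $K$ is real closed, algebraically closed, or has a nontrivial henselian valuation.
\end{thm}

\begin{thm}\label{domains}
Every definable integral domain is a henselian local ring. In particular, every definable valuation ring is henselian.
\end{thm}

\noindent
Before the proofs we deduce the classification. Following~\cite{ACGZ}, a valuation $v$ is \textbf{finitely ramified} if for each integer $n\geq1$ only finitely many elements of the value group lie between $0$ and $v(n)$. This is automatic in residue characteristic zero.

\begin{cor}\label{classification}
For an infinite field $F$ the following are equivalent:
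\begin{enumerate}
\item $F$ has a distal expansion;
\item some elementary extension of $F$ is interpretable in a distal structure;
\item $F$ has a finitely ramified henselian valuation, possibly trivial, whose residue field is real closed, algebraically closed of characteristic zero, or finite.
\end{enumerate}
\end{cor}
\begin{proof}
We use the Main Theorem of~\cite{ACGZ}: a henselian valued field has a distal expansion iff it is finitely ramified and both its value group and its residue field have distal expansions.

The implication (3)$\Rightarrow$(1) is known. It follows from that theorem, since the listed residue fields have distal expansions, and so does every ordered abelian group~\cite{Okura}. For (1)$\Rightarrow$(2), pass to a sufficiently saturated model of the expansion.

Assume (2), say $F\preccurlyeq K$. A henselian valuation ring with finite residue field is definable in the language of rings~\cite{Fehm}. So if $\cO_K$ has finite residue field, then $(K,\cO_K)$ has a distal expansion, and is therefore finitely ramified. By Theorem~\ref{main}, $\cO_K$ is thus as in (3) in all cases. Since $F$ is relatively algebraically closed in $K$, the ring $\cO_K\cap F$ is henselian, and by Hensel's lemma its residue field is relatively algebraically closed in that of $\cO_K$. Finite ramification passes to subfields. So $\cO_K\cap F$ is as in (3).
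\end{proof}

\subsection{The valuation}
Put
\[
\cO_K \ := \ \{a\in K:(0:1)\notin z(1,a)\}.
\]
For $a\in\cO_K$ let $\st(a):=\{\zeta\in\Omega:(1:\zeta)\in z(1,a)\}$. This is a conjugacy class over $\FF_p$ or over $\R$.

\begin{lemma}\label{valuation}
$\cO_K$ is a valuation ring of $K$, with maximal ideal $\fm_K=\{a\in K:(1:0)\in z(1,a)\}$. There is a ring homomorphism $\res:\cO_K\to\Omega$ with kernel $\fm_K$ such that $\res(a)\in\st(a)$ for all $a\in\cO_K$.
\end{lemma}
\begin{proof}
The numbers (1)--(3) refer to Lemma~\ref{functorial}. By (1), $\Z\subseteq\cO_K$. Let $a,b\in\cO_K$ be nonzero, and let $\zeta\in z(1,a,b,a+b,ab)$. Suppose $\zeta_0=0$. Then $\zeta_1=\zeta_2=0$ by (3), and $\zeta_3=0$ by (1). So $\zeta_4\neq0$, and
\[
(0:1) \ = \ (\zeta_1:\zeta_4) \ \in \ z(a,ab) \ = \ z(1,b),
\]
a contradiction. Hence $\zeta_0\neq0$, and (3) gives $a+b,ab\in\cO_K$. So $\cO_K$ is a ring.

For $a\neq0$ we have $z(1,a^{-1})=z(a,1)$. Thus $a^{-1}\notin\cO_K$ iff $z(1,a)=\{(1:0)\}$, and in that case $a\in\cO_K$. So $\cO_K$ is a valuation ring with the stated maximal ideal.

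Let $a_1,\ldots,a_r\in\cO_K$ be distinct. By (3), each point of $z(1,a_1,\ldots,a_r)$ has the form $(1:\zeta_1:\cdots:\zeta_r)$ with $\zeta_i\in\st(a_i)$. By (1), the map $a_i\mapsto\zeta_i$ preserves all polynomial equations over $\Z$. The product of the finite sets $\st(a)$, for $a\in\cO_K$, is compact, so it contains a ring homomorphism $\res$. Its kernel is $\{a:\st(a)=\{0\}\}=\fm_K$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $K'$ be a finite Galois extension of $K$. After a choice of basis, the field $K'$, the inclusion $K\to K'$, and the elements of $\Gal(K'/K)$ are all definable. By Lemma~\ref{functorial}(4), $\cO_{K'}\cap K=\cO_K$, and $\cO_{K'}$ is invariant under $\Gal(K'/K)$. This group acts transitively on the extensions of $\cO_K$ to $K'$. So $\cO_{K'}$ is the only extension, and $\cO_K$ is henselian. Let $\bm k$ be its residue field.

\textbf{Case 1:} \emph{$\Omega=\overline{\FF}_p$.} Put $s:=s(\sigma_0)$. For $a\in\cO_K$, the algebra given by Fact~\ref{proj} for $P_{\sigma_0}(1,a)$ has at most $s^s$ elements, and $z(1,a)$ is a point of its spectrum. So $\res(a)$ lies in a subfield of $\overline{\FF}_p$ with at most $s^s$ elements. Hence $\bm k$ is finite.

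\textbf{Case 2:} \emph{$\Omega=\CC$.} Then $\bm k$ has characteristic zero. Let $\bm k'$ be a finite Galois extension of $\bm k$. By henselianity there is a finite Galois extension $K'$ of $K$ with residue field $\bm k'$ such that $\Gal(K'/K)\to\Gal(\bm k'/\bm k)$ is onto. Let $\res':\cO_{K'}\to\CC$ be given by Lemma~\ref{valuation}. For $a\in\cO_{K'}$ and $\phi\in\Gal(K'/K)$ we have
\[
\res'(\phi a) \ \in \ \st(\phi a) \ = \ \st(a),
\]
and $\st(a)$ has at most two elements. As $\res'$ induces an embedding of $\bm k'$, each element of $\bm k'$ has at most two conjugates over $\bm k$. Taking a primitive element gives $[\bm k':\bm k]\leq2$. By the Artin--Schreier theorem, $\bm k$ is real closed or algebraically closed.\qed

\subsection{Proof of Theorem~\ref{domains}}
Let $R$ be a definable domain. Finite domains are fields, so we may assume that $R$ is infinite, with fraction field $K$.

\medskip\noindent
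We claim that every nonunit $a$ of $R$ lies in $\fm_K$. Put $t:=(1,a)$, and let $\sigma$ dominate $\{aR\}$. Suppose $a\notin\fm_K$. Then $T_1$ vanishes at no point of $Z_\sigma(t)$, so its image is a unit in each of the two algebras given by Fact~\ref{proj}. Hence for large $m$, Corollary~\ref{subgroups} applies to $Y=aR$, $\Lambda=S_m$ and $H=T_1S_{m-1}$. Taking $b=T_0^m$ gives $1\in aR$, a contradiction. This proves the claim. It follows that $a$ and $1-a$ are never both nonunits, so $R$ is local.

\medskip\noindent
Thus every definable domain is local, and henselianity follows by a standard argument. Let $\fn$ be the maximal ideal of $R$, and let $f\in R[X]$ be monic with a simple root modulo $\fn$. After a translation, $f=Xg+c$ with $c\in\fn$ and $g(0)\notin\fn$. Adjoin to $R$ all roots of $f$ in an algebraic closure of $K$, and choose a maximal ideal above $\fn$. It contains some root $\alpha$. The domain $R[\alpha]$ is a finitely generated $R$-submodule of $K(\alpha)$, so it is definable, and hence local. Its maximal ideal contains $\alpha$ and lies above $\fn$, so $g(\alpha)$ is a unit and $\alpha=-c/g(\alpha)\in\fn R[\alpha]$. Therefore $R[\alpha]=R+\fn R[\alpha]$. By Nakayama's lemma $R[\alpha]=R$, and $\alpha\in\fn$ is the required root.\qed

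\section{Connection to dense multiplicative groups}\label{pairs}

\noindent
Let $\Gamma$ be a dense subgroup of $\R^{>0}$ of finite rank. Then $(\R;+,\cdot,\Gamma)$ is NIP~\cite{GH}. These expansions belong to one of the three classes of pairs whose non-distality was studied by Hieronymi and Nell~\cite{HN}. Simon asked whether such pairs have distal expansions, and Nell expected that they all do~\cite[\S1]{Nell}. Other NIP expansions of the real field with no distal expansion are constructed in~\cite{HNW}. The case $r=0$ of Theorem~\ref{point} gives an obstruction that applies to Simon's question.

\begin{prop}\label{noise}
Suppose $K$ has a definable field ordering, and let $Y\subseteq K$ be definable. Then there is no nonempty open interval of $\R$ in which both $\Q\cap Y$ and $\Q\setminus Y$ are dense.
\end{prop}
\begin{proof}
Consider the lattice $\Z\subseteq K$. For an affine family containing the half-lines we have $\Delta_N(N)=1$ for all $N$, so $\rho(1)=1$. For $t=(1)$, each $S_m$ is a copy of this lattice. Hence $z(1)$ lies over $\R$, and Theorem~\ref{point} gives $P_\sigma(\Z)=\Z$ for all $\sigma$. So every sequence of integers that is $o(N_j)$ is negligible for every test.

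Suppose there is such an interval. After a rational affine change of variable, it contains $[-1,1]$. Apply Proposition~\ref{domination} to the family $\{cY:c\in K\}$, with $\Lambda=\Z$, $\theta=1$ and $Y_j:=N_jY$, to get $(g_j)$. Each rational number eventually lies in $N_j^{-1}\Z$. So by density there are integers $h_j,h_j'=o(N_j)$ such that eventually $g_j+h_j\in Y_j$ and $g_j+h_j'\notin Y_j$. This contradicts the choice of $(g_j)$.
\end{proof}

\begin{cor}
Let $\Gamma\subseteq\R^{>0}$ be a subgroup of finite rank that contains two multiplicatively independent rational numbers, for instance $\Gamma=2^\Z3^\Z$. Then $(\R;+,\cdot,\Gamma)$ has no distal expansion.
\end{cor}
\begin{proof}
The group $\Gamma\cap\Q$ is dense in $\R^{>0}$. It is a proper subgroup of $\Q^{>0}$, so $\Q^{>0}\setminus\Gamma$ is dense too. In every model of the theory, the ordering is definable and the predicate has the same rational points. Now apply Proposition~\ref{noise}.
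\end{proof}

\noindent
In particular, Proposition~\ref{noise} fails for NIP structures, and our argument does not prove Shelah's conjecture for arbitrary NIP fields. For the same reason it does not settle the further prediction of~\cite{ACGZ}, that every NIP field which interprets no infinite field of positive characteristic has a distal expansion. The proof of Proposition~\ref{domination} needs the set $C$ in Fact~\ref{EH} to come from a definable family, which suggests an intermediate case:

\begin{question}
Does Theorem~\ref{main} hold in NIP structures whose definable relations have the strong Erd\H{o}s--Hajnal property, with no definability condition on the homogeneous sets?
\end{question}

\noindent
Commutativity is used throughout \S\ref{pointsection}, so we also ask:

\begin{question}
Is every division ring interpretable in a distal structure finite-dimensional over its center?
\end{question}

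\begin{thebibliography}{99}

\bibitem{AFZ} N. Alon, J. Fox, and Y. Zhao, \emph{Efficient arithmetic regularity and removal lemmas for induced bipartite patterns}, Discrete Anal. (2019).

\bibitem{ACGZ} M. Aschenbrenner, A. Chernikov, A. Gehret, and M. Ziegler, \emph{Distality in valued fields and related structures}, Trans. Amer. Math. Soc. \textbf{375} (2022), 4641--4710.

\bibitem{CS} A. Chernikov and S. Starchenko, \emph{Regularity lemma for distal structures}, J. Eur. Math. Soc. \textbf{20} (2018), 2437--2466.

\bibitem{CFTY} G. Conant, J. Freitag, C. Terry, and J. Ye, \emph{Progress on the stable fields conjecture}, arXiv:2611.31356.

\bibitem{CP} G. Conant and A. Pillay, \emph{Pseudofinite groups and VC-dimension}, J. Math. Log. \textbf{21} (2021).

\bibitem{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{Fehm} A. Fehm, \emph{Existential $\emptyset$-definability of henselian valuation rings}, J. Symb. Log. \textbf{80} (2015), 301--307.

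\bibitem{GN} A. Gehret and T. Nell, \emph{Hamel spaces and distal expansions}, arXiv:1811.12603.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{GH} A. G\"unayd{\i}n and P. Hieronymi, \emph{Dependent pairs}, J. Symb. Log. \textbf{76} (2011), 377--390.

\bibitem{HHJ} Y. Halevi, A. Hasson, and F. Jahnke, \emph{Definable V-topologies, henselianity and NIP}, arXiv:1901.05920.

\bibitem{Haussler} D. Haussler, \emph{Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension}, J. Combin. Theory Ser. A \textbf{69} (1995), 217--232.

\bibitem{HN} P. Hieronymi and T. Nell, \emph{Distal and non-distal pairs}, arXiv:1511.00130.

\bibitem{HNW} P. Hieronymi, T. Nell, and E. Walsberg, \emph{Wild theories with o-minimal open core}, arXiv:1707.02062.

\bibitem{HPS} E. Hrushovski, A. Pillay, and P. Simon, \emph{Generically stable and smooth measures in NIP theories}, Trans. Amer. Math. Soc. \textbf{365} (2013), 2341--2366.

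\bibitem{J2} W. Johnson, \emph{Dp-finite fields II: the canonical topology and its relation to henselianity}, arXiv:1910.05932.

\bibitem{J6} W. Johnson, \emph{Dp-finite fields VI: the dp-finite Shelah conjecture}, arXiv:2005.13989.

\bibitem{JFp} W. Johnson, \emph{Henselianity in NIP $\mathbb{F}_p$-algebras}, arXiv:2111.02095.

\bibitem{JNoeth} W. Johnson, \emph{Dp-finite and Noetherian NIP integral domains}, arXiv:2302.03315.

\bibitem{JTWY} W. Johnson, C.-M. Tran, E. Walsberg, and J. Ye, \emph{The \'etale-open topology and the stable fields conjecture}, J. Eur. Math. Soc. \textbf{26} (2024), 4033--4070.

\bibitem{JY} W. Johnson and J. Ye, \emph{Strongly stable fields}, arXiv:2610.41430.

\bibitem{Nell} T. Nell, \emph{Distal and non-distal behavior in pairs}, arXiv:1801.07149.

\bibitem{Okura} K. Okura, \emph{Distality in ordered abelian groups}, arXiv:2602.23256.

\bibitem{Simon} P. Simon, \emph{Distal and non-distal NIP theories}, Ann. Pure Appl. Logic \textbf{164} (2013), 294--318.

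\bibitem{Sisask} O. Sisask, \emph{Convolutions of sets with bounded VC-dimension are uniformly continuous}, Discrete Anal. (2021).

\end{thebibliography}

\end{document}
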